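\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Cs}{\mathscr C}
\newcommand{\Es}{\mathscr E}
\newcommand{\Fs}{\mathscr F}
\newcommand{\I}{\mathcal I}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ex}{ex}

\title[The basins of the Green currents]{The basins of attraction of the Green currents of endomorphisms of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be the Green current of a non-invertible holomorphic endomorphism of $\mathbb P^k$. For every $p$, we determine all the positive closed $(p,p)$-currents whose normalized pull-backs converge to $T^p$. The necessary and sufficient condition is the vanishing of finitely many generalized Lelong numbers along totally invariant subvarieties. We deduce exactly which maps have $T^p$ as their only totally invariant current, and exactly which analytic sets have equidistributed preimages.
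\end{abstract}

\maketitle

\noindent{\bf Notation.}
We set $X:=\mathbb P^k$ and let $\omega=dd^c\log|z|$ be the Fubini--Study form of mass $1$. Positivity is meant in the strong sense. A current has \emph{dimension} $r$ if its bi-dimension is $(r,r)$. We write $\|Q\|$ for the mass of $Q$, and $\Cs_p$ for the set of positive closed $(p,p)$-currents of mass $1$ on $X$. Smooth forms are dense in $\Cs_p$. The sign $\lesssim$ hides a multiplicative constant, and $O_n(1)$ is a quantity whose bound may depend on $n$.

We use the distance $\delta(x,y):=|x\wedge y|/(|x||y|)\le 1$. For a closed set $Y$ we put $h_Y:=-\log\dist(\cdot,Y)$, with $h_\varnothing:=0$. For a homogeneous polynomial $P$ of degree $t$ we put $\|P(x)\|:=|P(x)|/|x|^t$ and $h_P:=-\log\|P\|$. We call $P$ \emph{normalized} if $h_P\ge0$, and we let $\|P(x)\|_m$ be the largest of the $\|\partial^\mu P(x)\|$ with $|\mu|\le m$.

\section{Introduction}

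Let $f$ be a holomorphic endomorphism of $X$ of algebraic degree $d\ge2$, and let $1\le p\le k$. The operator $L:=d^{-p}f^*$ acts continuously on $\Cs_p$ \cite{DS07}. The forms $L^n\omega$ converge to the Green current $T$, with uniform convergence of the potentials, and $L^n\omega^p\to T^p$. The equidistribution problem asks for which $S\in\Cs_p$ we have
\begin{equation}\label{e:cv}
L^nS\to T^p\quad\text{as } n\to\infty .
\end{equation}

Obstructions come from the analytic sets $Y$ with $f^{-1}(Y)=Y$, called totally invariant. There are finitely many of them \cite[Corollary 6.5]{DS08}. Let $\Fs$ be the family of their irreducible components, including $X$, and let $\Es$ be the union of the members of $\Fs$ other than $X$.

For $p=k$, \eqref{e:cv} holds if and only if $S(\Es)=0$, see \cite{BrD01,DS03,DS10}. For $k=2$ and $p=1$ the problem was solved by Favre and Jonsson \cite{FJ03,FJ07}. For $p=1$ and any $k$, sufficient conditions are given in \cite{FS95,Gue03,DS08,Par11,Taf11}. Our main concern is the range $1<p<k$. There, \eqref{e:cv} was proved for linear subspaces outside a pluripolar set \cite{RS97}, for all $S$ when $f$ is Zariski generic \cite[Theorem 5.4.4]{DS09}, and by Ahn for $S$ smooth near a certain invariant analytic set \cite{Ahn16}, see also \cite{Ahn24}. We solve the problem for all $f$, $p$, and $S$. The answer involves two notions.

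\begin{definition}
A variety $E\in\Fs$ is \emph{$d$-superattracting} if there is $c>0$ such that, for every $n\ge1$, we have
$\dist(f^n(x),f^n(E))\le O_n(1)\dist(x,E)^{cd^n}$ on $X$.
\end{definition}

This holds for $X$ and for the hypersurfaces in $\Fs$. It fails for the origin under the map $(x,y)\mapsto(y^d,y-x^d)$ of $\mathbb P^2$, although this point is totally invariant.

For a proper analytic set $E$, choose equations $P_j$ of a common degree $t$ and set $\rho_E:=\frac1{2t}\log\sum\|P_j\|^2$. We scale the $P_j$ so that $\rho_E\le0$.

\begin{definition}
Let $E\ne X$ be irreducible of codimension $\kappa$, and set $l:=\min(k-p,\kappa-1)$. The \emph{excess} of $S\in\Cs_p$ along $E$ is
\[
\ex(S,E):=1-\int_{X\setminus E}S\wedge(\omega+dd^c\rho_E)^l\wedge\omega^{k-p-l}.
\]
\end{definition}

This number is non-negative, and its vanishing does not depend on the equations. It is the mass of $S$ on $E$ if $E$ is a hypersurface, and it is comparable to the Lelong number if $E$ is a point. Here is our main result.

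\begin{theorem}\label{t:main}
Let $f$ be a holomorphic endomorphism of $\mathbb P^k$ of algebraic degree $d\ge2$, and let $S\in\Cs_p$ with $1\le p\le k$. Then $d^{-pn}(f^n)^*S\to T^p$ if and only if
\begin{itemize}
\item[{\rm(a)}] $S$ has no mass on $\Es$, and
\item[{\rm(b)}] $\ex(S,E)=0$ for every $d$-superattracting $E\in\Fs\setminus\{X\}$.
\end{itemize}
\end{theorem}

The rigidity proved in \cite{DS09} for generic maps can now be characterized.

\begin{corollary}\label{c:rigid}
The following properties are equivalent.
\begin{itemize}
\item[{\rm(i)}] $T^p$ is the only $S\in\Cs_p$ such that $f^*S=d^pS$.
\item[{\rm(ii)}] $L^nS\to T^p$ uniformly in $S\in\Cs_p$.
\item[{\rm(iii)}] Every $E\in\Fs\setminus\{X\}$ has dimension less than $k-p$ and is not $d$-superattracting.
\end{itemize}
\end{corollary}

For currents of integration, the theorem reads as follows. We say that an analytic set $H$ of pure codimension $p$ meets $E$ \emph{properly} if $H\cap E$ is empty or of dimension $\dim E-p$.

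\begin{corollary}\label{c:var}
Let $H$ be an analytic set of pure codimension $p$. Then $d^{-pn}(f^n)^*[H]\to(\deg H)T^p$ if and only if no component of $H$ lies in $\Es$ and $H$ meets properly every $d$-superattracting $E\in\Fs$.
\end{corollary}

In particular, it is enough that $H$ meets all the members of $\Fs$ properly, which is the statement of \cite[Conjecture 1.4]{DS08}. That hypothesis is in general stronger than necessary.

\subsection*{Strategy of the proof of Theorem \ref{t:main}}
The use of the diagonal follows the work of Bianchi and Dinh \cite{BD23} on mixing of all orders for automorphisms. They move their problem to the diagonal of $X\times X$ and gather many times of the dynamics in a single function. They then dominate its $dd^c$, uniformly in these times, by a positive closed current whose mass is controlled by cohomology, and conclude with the comparison principle of \cite{DNV18}. Their H\"older estimates use the invertibility of the map. We work with logarithmic singularities instead.

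For a positive closed current $R$ of dimension less than $p$, let $\Theta(S,R)$ be the density of $S\otimes R$ along the diagonal. In Section \ref{s:polar} we show that \eqref{e:cv} holds if $\sup_R\Theta(L^nS,R)\to0$. We also bound $\Theta(L^nS,R)$ by the density of $S$ with the normalized image of $R$ under $f^n$, up to terms of lower dimension, with a constant independent of $n$. For $p=1$ such statements go back to \cite{Gue03,DS08} and \cite{Fav99}. The proof combines an analogue of Nevanlinna's lemma on the logarithmic derivative with a chain of polar varieties, in the spirit of \cite{Gab99}.

In Section \ref{s:proof} we gather the pull-backs of the diagonal at $N$ different times in one quasi-plurisubharmonic function, whose class does not depend on $N$. Since $S\otimes R$ has dimension less than $k$, the $N$ densities add up to $o(N)$. The function is built from auxiliary polynomials, as in Diophantine approximation. It replaces the self-intersection inequality used in \cite{DS08}. The lower bounds needed for these polynomials are proved in Section \ref{s:points}, which is where $d$-superattracting varieties appear. We do not need the members of $\Fs$ to be smooth or linear; see \cite{LM26} for that question.

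\section{Generalized Lelong numbers and densities}\label{s:lelong}

The map $f$ permutes $\Fs$. Passing to an iterate changes neither $\Fs$, nor its $d$-superattracting members, nor the validity of \eqref{e:cv}. So we assume that $f^{-1}(E)=E$ for all $E\in\Fs$. We write $F:=f^n$ and $D:=d^n$, and we use the same letters for homogeneous lifts. We have $L^n\omega=\omega+dd^cg_n$ with $g_n\le0$ uniformly bounded. On currents of dimension $r$ we set $\Lambda:=d^{-r}f_*$. This operator preserves the mass, and $\Lambda L={\rm id}$.

\subsection{Weights}
We work on $X$ with $\alpha:=\omega$, or on $X\times X$ with $\alpha:=\omega_x+\omega_y$ and the map $f\times f$. Write $\alpha_\varphi:=\alpha+dd^c\varphi$. A \emph{weight} is an $\alpha$-psh function $\varphi\le0$ such that $e^\varphi$ is continuous. Set $\varphi_s:=\max(\varphi,-s)$. For a positive closed current $Q$ of dimension $r$, define as in \cite[Chapter III]{Dem}
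\[
\nu_s(Q,\varphi):=\|Q\|-\int_{\{\varphi>-s\}}\alpha_\varphi^r\wedge Q
\quad\text{and}\quad
\nu(Q,\varphi):=\lim_{s\to\infty}\nu_s(Q,\varphi).
\]
By Stokes' formula, for every continuous $\alpha$-psh function $\psi$ equal to $\varphi$ on $\{\varphi>-s\}$,
\begin{equation}\label{e:stokes}
\nu_s(Q,\varphi)=\int_{\{\varphi\le-s\}}\alpha_\psi^r\wedge Q .
\end{equation}
So $\nu_s$ is non-negative and non-increasing in $s$, and both $\nu_s$ and $\nu$ are linear and upper semi-continuous in $Q$. Let $\varphi^{[n]}:=D^{-1}\varphi\circ F+g_n$, where on $X\times X$ one reads $F\times F$ and $g_n(x)+g_n(y)$. This is a weight, and
\begin{equation}\label{e:push}
\nu(Q,\varphi^{[n]})=\nu(\Lambda^nQ,\varphi).
\end{equation}

\begin{lemma}\label{l:dom}
If $\psi$ is continuous and $\alpha$-psh, and $|\psi|\le As$ with $A\ge1$, then
\[
\int_{\{\varphi\le-s\}}(\alpha+\alpha_\psi)^r\wedge Q\le(8A)^r\nu_{s/2}(Q,\varphi).
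\]
In particular, if $\varphi\le c\varphi'+O(1)$ for two weights and some $c>0$, then $\nu(Q,\varphi')\le C_c\,\nu(Q,\varphi)$.
\end{lemma}

\begin{proof}
The function $\max(\varphi,\psi/(8A)-3s/4)$ equals its first entry on $\{\varphi>-s/2\}$ and its second entry near $\{\varphi\le-s\}$. Apply \eqref{e:stokes} to it. For the last assertion, take for $\psi$ a truncation of $\varphi'$.
\end{proof}

For a continuous $\alpha$-psh function $\phi\le0$, consider the energy
$\I(Q,\phi):=-\sum_{l=0}^r\int\phi\,\alpha_\phi^l\wedge\alpha^{r-l}\wedge Q$.

\begin{lemma}\label{l:energy}
With constants depending only on $k$, the following hold.
\begin{itemize}
\item[{\rm(i)}] $s\,\nu_s(Q,\varphi)\le\I(Q,\varphi_s)\lesssim t\|Q\|+s\,\nu_t(Q,\varphi)$ for $0<2t\le s$.
\item[{\rm(ii)}] If $\psi\le\phi$ is continuous and $\alpha$-psh, then $\I(Q,\phi)\le\I(Q\wedge\alpha_\psi,\phi)-\int\psi\,\alpha^r\wedge Q$.
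\item[{\rm(iii)}] If $\beta,\beta'$ are cohomologous positive closed $(1,1)$-currents with continuous potentials, then $\nu(Q\wedge\beta^l,\varphi)\lesssim\nu(Q\wedge\beta'^l,\varphi)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The term $l=r$ gives the lower bound. The set $\{\varphi>-2t\}$ contributes $O(t\|Q\|)$. On its complement, the mass of $\alpha_{\varphi_s}^l\wedge\alpha^{r-l}\wedge Q$ is unchanged when $\varphi_s$ is replaced by $\varphi_{2t}$, and Lemma \ref{l:dom} applies.

Integration by parts gives $\I(Q\wedge dd^c\psi,\phi)=-\int\psi\,(\alpha_\phi^r-\alpha^r)\wedge Q$, which implies (ii). It also shows that $\I(Q\wedge\beta^l,\varphi_s)-\I(Q\wedge\beta'^l,\varphi_s)$ is bounded in $s$. So (iii) follows from (i).
\end{proof}

By \L ojasiewicz's inequality, $-\rho_E$ and $h_E$ are comparable up to multiplicative and additive constants. For $E\in\Fs\setminus\{X\}$, the same is true of $h_E$ and $h_E\circ f$.

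\begin{lemma}\label{l:excess}
Let $E\in\Fs$ have codimension $\kappa\ge1$, and let $S\in\Cs_p$.
\begin{itemize}
\item[{\rm(i)}] If $S=[H]/\deg H$, then $\ex(S,E)=0$ if and only if $H$ meets $E$ properly. We also have $\ex(T^p,E)=0$.
\item[{\rm(ii)}] If $\ex(S,E)=0$, then $\ex(LS,E)=0$ and $\nu(S,\theta\rho_E)\le2^k\theta^\kappa$ for $0<\theta\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\ex(S,E)=\nu(S\wedge\omega^b,\rho_E)$ with $b:=\max(\dim E-p+1,0)$.

(i) The current $[H]\wedge\omega^b$ is the average of the $[H\cap\Pi]$ over the linear subspaces $\Pi$ of codimension $b$. By comparison with the Lelong number at a point, $\nu([H\cap\Pi],\rho_E)>0$ exactly when $H\cap\Pi$ meets $E$. This gives the first assertion. Averaging over linear subspaces $H$ gives $\ex(\omega^p,E)=0$, and Lemma \ref{l:energy}(iii) gives the second one.

(ii) Lemmas \ref{l:energy}(iii) and \ref{l:dom} and \eqref{e:push} give
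$\ex(LS,E)\lesssim\nu(L(S\wedge\omega^b),\rho_E^{[1]})=\ex(S,E)$. Next,
\[
\nu(S,\theta\rho_E)=\sum_l\binom{k-p}l\theta^l(1-\theta)^{k-p-l}\nu(S\wedge\omega^{k-p-l},\rho_E),
\]
and the terms with $l<\kappa$ vanish by Lemma \ref{l:dom}.
\end{proof}

\subsection{Densities along the diagonal}
On $X\times X$, let $u:=\frac12\log\delta$ and $\Omega:=\alpha_u$. We have $\Omega\ge\alpha/2$, and $\Omega$ extends to a K\"ahler form on the blow-up of the diagonal $\Delta$. Fix a smooth convex function $\chi$ with $\chi(t)=t$ for $t\ge1$ and $\chi'(t)=e^{4t}/2$ for $t\le0$. For $s\ge1$ set
\[
v_s:=\chi(u+s)-s\quad\text{and}\quad\Omega_s:=\alpha_{v_s}\ge\alpha/2 .
\]
The function $v_s$ is smooth, $u\le v_s\le0$, $|v_s-u_s|\le1$, and $v_s=u$ on $\{u\ge1-s\}$. The smooth form $\beta:=dd^c\delta^2+2\delta^2\alpha$ is positive, and $\omega_x+\beta$ is strictly positive near $\Delta$. On $\{u\le-s\}$ we have $\Omega_s\ge e^{4s}\beta/8$. Hence
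\begin{equation}\label{e:near}
\omega_y\lesssim\omega_x+e^{-4s}\Omega_s\quad\text{and}\quad\omega_x\lesssim\omega_y+e^{-4s}\Omega_s\qquad\text{on }\{u\le-s\}.
\end{equation}

For positive closed currents $S,R$ on $X$, set $\Theta(S,R):=\nu(S\otimes R,u)$. This is a numerical version of the density of \cite{DS18}. Let $\vartheta_i(S)$ be the supremum of $\Theta(S,R)$ over all $R$ of mass $1$ and dimension at most $i$, with $\vartheta_{-1}:=0$.

\begin{lemma}\label{l:lower}
Let $S\in\Cs_p$, and let $R$ be positive closed, of mass $1$ and dimension $i$. Let $\gamma$ be a weight on $X$ such that $R$ has no mass on $\{\gamma=-\infty\}$. Then, for $\varphi:=\max(u^{[n]},\gamma(y))$, we have $\nu(L^nS\otimes R,\varphi)\lesssim\vartheta_{i-1}(S)$, with a constant depending only on $k$.
\end{lemma}

\begin{proof}
Set $Q:=L^nS\otimes R$. As $\int\gamma_s(y)\,\alpha^r\wedge Q=o(s)$, Lemma \ref{l:energy}(i),(ii) gives
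$s\,\nu(Q,\varphi)\le\I(Q\wedge\alpha_{\gamma_s(y)},\varphi_s)+o(s)$.
Along a sequence $s\to\infty$, the current $Q\wedge\alpha_{\gamma_s(y)}$ converges to
\[
Q':=(L^nS\wedge\omega)\otimes R+L^nS\otimes R',
\]
where $R'$ has dimension $i-1$ and mass $1$, or vanishes if $i=0$. Lemma \ref{l:energy}(i) and semi-continuity give $\nu(Q,\varphi)\lesssim\nu_t(Q',\varphi)$ for every $t$. By Lemmas \ref{l:dom} and \ref{l:energy}(iii) and \eqref{e:push}, we obtain
\[
\nu(Q,\varphi)\lesssim\nu(Q',u^{[n]})\lesssim\Theta(S\wedge\omega,\Lambda^nR)+\Theta(S,\Lambda^nR').
\]
Finally, \eqref{e:near} gives $\Theta(S\wedge\omega,\Lambda^nR)\lesssim\Theta(S,\Lambda^nR\wedge\omega)$.
\end{proof}

\section{Polar varieties and pull-backs of currents}\label{s:polar}

In this section $n\ge1$ and $q:=k-p+1$. The constants in $\lesssim$ do not depend on $n$.

\subsection{The polar inequality}

\begin{lemma}\label{l:w}
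Let $Y\subset X$ be a smooth transverse intersection of $j<k$ hypersurfaces of degree $\lesssim D$, and let $r:=k-j$. There is a function $w=\log(|\mathbf A|/|P|)\ge0$ on $Y$ with the properties below. Here $P$ and the entries of the vector $\mathbf A$ are homogeneous polynomials of a common degree $\lesssim D$, and $\mathbf A$ has no zero on $Y$.
\begin{itemize}
\item[{\rm(i)}] $\omega\le e^{2w}F^*\omega$ on $Y$.
\item[{\rm(ii)}] $\int_Yw\,\omega_\phi^l\wedge\omega^{r-l}\lesssim(1+\|\phi\|_\infty)D^{j+1}$ for all $l$ and all smooth $\omega$-psh functions $\phi$.
\item[{\rm(iii)}] $\int(1+w)^2dm\lesssim D^{3j+2}(1+\log K)^2$ if $K\ge1$ and $m\le K\omega^r$ is a positive measure on $Y$ of mass $\lesssim D^j$.
\item[{\rm(iv)}] $\int_Y(1+w)^{-1-\epsilon}dw\wedge d^cw\wedge\Xi\lesssim\epsilon^{-1}D^{j+1}\|\Xi\|$ for all $\epsilon>0$ and all smooth positive closed $(r-1,r-1)$-forms $\Xi$ on $X$.
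\end{itemize}
\end{lemma}

\begin{proof}
Let $G_1,\dots,G_j$ define $Y$ and let $dG:=dG_1\wedge\dots\wedge dG_j$. For $I\subset\{0,\dots,k\}$ with $|I|=r+1$, write $dG\wedge dz_I=A_I\,dz$ and $dG\wedge dF_I=B_I\,dz$ on $\C^{k+1}$. The Euclidean Jacobian of $F$ on the cone over $Y$ is $|B|/|A|$. By Euler's identity, $(F^*\omega)^r=J^2\omega^r$ on $Y$, with
\[
J=\frac{|B|\,|z|^{r+1}}{D\,|A|\,|F|^{r+1}}=\frac{|\mathbf B|}{|\mathbf A_0|}.
\]
Here $\mathbf A_0,\mathbf B$ are vectors of polynomials of a common degree $\lesssim D$, and $\mathbf A_0$ has no zero on $Y$.

Let $\tau$ be the probability measure $(L^n\omega)^r\wedge[Y]/\deg Y$. We have $\int J^{-2}d\tau=D^{-r}$, so $\int\log J\,d\tau\ge0$ by Jensen's inequality. By averaging over unit vectors $\xi$, we find $P=\xi\cdot\mathbf B$ with $\int\log(|\mathbf B|/|P|)\,d\tau\lesssim1$. Take $\mathbf A:=M^{kn}\mathbf A_0$, where $M\ge1$ bounds the differential of $f$. Then $w\ge\log(M^{kn}/J)\ge0$, property (i) holds, and $\int w\,d\tau\lesssim n$.

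The current
\begin{equation}\label{e:PL}
dd^c(w[Y])=dd^c\log|\mathbf A|\wedge[Y]-[Y\cdot\{P=0\}]
\end{equation}
is a difference of positive closed currents of mass $\lesssim D^{j+1}$. Hence, replacing one factor $\omega$ by $\omega_\phi$ in an integral of $w$ changes it by $O(\|\phi\|_\infty D^{j+1})$. Since the $g_n$ are uniformly bounded, (ii) follows from the bound on $\int w\,d\tau$.

On the Grassmannian of linear subspaces $\Pi$ of codimension $r$, let $W(\Pi)$ be the sum of $w$ over $Y\cap\Pi$. By (ii) and \eqref{e:PL}, $D^{-j-1}W$ belongs to a bounded family of differences of quasi-psh functions. The Skoda--H\"ormander estimate bounds the integral of $\exp(cD^{-j-1}W)$ for some $c>0$. As $w\ge0$, Crofton's formula gives $\int_Y\exp(cD^{-j-1}w)\,\omega^r\lesssim D^j$. We obtain (iii) by splitting the integral where $w$ equals a large multiple of $D^{j+1}(1+\log K)$.

Finally, let $\zeta$ be a smooth concave increasing function on $[0,\infty)$, constant near infinity, with $\zeta'\le1$. Then $\zeta(w)$ is smooth on $Y$, and Stokes' formula gives
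\[
\int_Y-\zeta''(w)\,dw\wedge d^cw\wedge\Xi=\int_Y\zeta'(w)\,dd^c\log|\mathbf A|\wedge\Xi\lesssim D^{j+1}\|\Xi\|.
\]
We obtain (iv) by letting $-\zeta''(w)$ increase to $\epsilon(1+w)^{-1-\epsilon}$.
\end{proof}

Let $\pi_1,\pi_2$ be the projections of $X\times X$. By a \emph{kernel} we mean an integrable form $\mathcal K$ on $X\times X$ which is invariant under the diagonal action of the unitary group. If $S$ is smooth, so is $\mathcal K[S]:=\pi_{2*}(\mathcal K\wedge\pi_1^*S)$. By \cite{BGS94}, see also \cite[Section 2.3]{DS09}, there is a kernel $\mathcal K_0=u\beta_1+\beta_2$, with $\beta_1,\beta_2$ smooth on the blow-up of $\Delta$, such that $dd^c\mathcal K_0=[\Delta]-\sum_l\omega_x^l\wedge\omega_y^{k-l}$. For a smooth $S\in\Cs_p$, the form $U_S:=\mathcal K_0[S]$ therefore satisfies
\begin{equation}\label{e:green}
dd^cU_S=S-\omega^p\quad\text{and}\quad\pm U_S\lesssim G_S:=\big((1-u)\Omega^{k-1}\big)[S].
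\end{equation}

\begin{proposition}\label{p:polar}
Let $S\in\Cs_p$ be smooth and let $s_0\ge2$. Let $\Psi\le K\omega^q$ be a smooth positive closed $(q,q)$-form of mass at most $2^k$, with $K\ge1$. For $0\le j<p$, there are $Y_j$ of codimension $j$ and $w_j$ as in Lemma \ref{l:w} such that, setting $R_j:=D^{-p}F_*(w_j[Y_j]\wedge\Psi)$, we have for all integers $2\le s\le s_0$
\[
D^{-p}\int F^*G_S\wedge\Psi\ \lesssim\ \frac{n+s+\log K}D+\sum_{j=0}^{p-1}\int_{\{u\le1-s\}}\Omega_s^{k-1-j}\wedge(S\otimes R_j).
\]
The constants depend only on $f$.
\end{proposition}

\begin{proof}
Set $\hat\Omega:=(\Omega+\Omega_s)/2$. Its powers of order at most $k-1$ are closed kernels. For an effective cycle $Y$ of codimension $j<p$, let
\[
I(Y):=D^{-p}\int_YF^*\big(((v_s-u)\hat\Omega^{k-1-j})[S]\big)\wedge\Psi .
\]
This depends continuously on $Y$. Set $I(Y):=0$ in codimension $p$. Since $1-u\le s+2+(v_s-u)$, the left-hand side of the statement is $\lesssim s/D+I(X)$.

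Start with $Y_0:=X$. Suppose that $Y=Y_j$ is constructed, and take $w=w_j$ and $P$ from Lemma \ref{l:w}. Let $a:=k-1-j$. We pull back kernels to $X\times Y$ by ${\rm id}\times F$, with $S$ on the first factor and $\Psi$ on the second. The positive measure $\sigma:=D^{-p}\hat\Omega^a\wedge S\wedge\Psi$ has mass $\lesssim D^{-p}D^{p-1-j}\deg Y\lesssim D^{-1}$.

We first replace $-u$ by $w$. As $\omega_x^q\wedge S=0$, \eqref{e:near} gives $\omega_y^q\wedge S\lesssim e^{-4m}\Omega_m^q\wedge S$ on $\{u\le-m\}$. Using Lemma \ref{l:w}(i) and computing the last integrals in cohomology, we get
\[
\int e^{-u-2qw}d\sigma\le K\int_{X\times Y}e^{-u}\hat\Omega^a\wedge S\wedge\omega_y^q
\lesssim K\sum_{m\ge1}e^{-3m}\int_{X\times Y}\hat\Omega^a\wedge\Omega_m^q\wedge S\lesssim KD^k .
\]
We have $-u\le2qw+\lambda+e^{-\lambda}e^{-u-2qw}$ for every $\lambda$. The choice $\lambda:=\log(KD^{k+1})$ gives
\[
I(Y)\le\int_{\{u\le1-s\}}-u\,d\sigma\lesssim\frac{n+\log K}D+\int_{\{u\le1-s\}}w\,d\sigma .
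\]

We now replace $\hat\Omega^a$ by $\Omega_s^a$ in the last integral, which turns it into the $j$-th term of the statement. The difference $\hat\Omega^a-\Omega_s^a$ is supported by $\{u\le1-s\}$ and equals $-dd^c\mathcal K$, where
\[
0\le\mathcal K:=\tfrac12(v_s-u)\sum_{l<a}\hat\Omega^l\wedge\Omega_s^{a-1-l}\lesssim(v_s-u)\hat\Omega^{a-1}.
\]
By \eqref{e:PL}, the error is
\[
D^{-p}\big\langle-dd^c(w[Y]),F^*(\mathcal K[S])\wedge\Psi\big\rangle\lesssim I(Y\cdot\{P=0\}).
\]
For $j=p-1$ it vanishes for a reason of degree. For $j<p-1$, set $Y_{j+1}:=Y\cap\{P'=0\}$, where $P'$ is a generic small perturbation of $P$. By Bertini's theorem this is a smooth transverse intersection, and we can arrange that $I(Y\cdot\{P=0\})\le I(Y_{j+1})+D^{-1}$ for all integers $s\le s_0$. The proposition follows after $p$ steps.
\end{proof}

\subsection{Two consequences}
The currents $R_j$ are positive, but in general not closed. We will use the following consequence of \eqref{e:stokes}. If $S$ and $R_j$ converge to closed currents $S'$ and $R'$, then the upper limit of the $j$-th integral above is at most $\nu_{s-1}(S'\otimes R',u)$.

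\begin{corollary}\label{c:one}
If $S_n\to S$ in $\Cs_p$, then $\limsup\|L^nS_n-T^p\|_{\mathcal C^{-2}}\lesssim\vartheta_{p-1}(S)$, where the norm is dual to the $\mathcal C^2$ norm.
\end{corollary}

\begin{proof}
Since $L^n$ is continuous, we can assume that $S_n$ is smooth. By \eqref{e:green},
$\|L^n(S_n-\omega^p)\|_{\mathcal C^{-2}}\lesssim D^{-p}\int F^*G_{S_n}\wedge\omega^q$.
Apply Proposition \ref{p:polar} with $\Psi=\omega^q$ and $s_0=n$. The current $R_j$ has dimension $i:=p-1-j$, and its mass is bounded by Lemma \ref{l:w}(ii). It is enough to show that its limit values are closed, since we can then let $n\to\infty$ and $s\to\infty$ in this order.

Let $i\ge1$ and let $\Phi$ be a test form of degree $2i-1$. With $\epsilon:=1/n$, the Cauchy--Schwarz inequality bounds $|\langle dR_j,\Phi\rangle|^2$ by a constant times
\[
D^{-2p}\int_{Y_j}\frac{dw_j\wedge d^cw_j}{(1+w_j)^{1+\epsilon}}\wedge F^*\omega^{i-1}\wedge\omega^q\ \cdot\int_{Y_j}(1+w_j)^{1+\epsilon}F^*\omega^i\wedge\omega^q .
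\]
The first integral is $\lesssim nD^{i+j}$ by Lemma \ref{l:w}(iv). The second is $\lesssim D^{i+j+1}$ by H\"older's inequality and Lemma \ref{l:w}(ii),(iii), with $K=e^{O(n)}$. So $|\langle dR_j,\Phi\rangle|^2\lesssim n/D\to0$.
\end{proof}

\begin{corollary}\label{c:two}
Let $S\in\Cs_p$, and let $R$ be positive closed, of mass $1$ and dimension $i<p$. Then
\[
\Theta(L^nS,R)\lesssim\Theta(S,\Lambda^nR)+\vartheta_{i-1}(S)+d^{-n},
\]
with a constant depending only on $f$.
\end{corollary}

\begin{proof}
Fix $n$ and set $b:=p-i$. For a large integer $t$, let $\Psi_t:=\Omega_t^{k-b+1}[R]$. This is a smooth positive closed $(q,q)$-form of mass at most $2^k$, and $\Psi_t\le e^{O(t)}\omega^q$. By \eqref{e:stokes}, $\I(R\otimes L^nS,v_t)\ge(t-1)\Theta(L^nS,R)$. Choose smooth forms $S_t\to S$ in $\Cs_p$ for which this energy changes by at most $1$. By \eqref{e:green} and integration by parts,
\[
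\I(R\otimes L^nS_t,v_t)=\I(R\otimes L^n\omega^p,v_t)-D^{-p}\int F^*U_{S_t}\wedge(\Psi_t-\|\Psi_t\|\omega^q).
\]
The first term on the right is $O_n(1)$, because $L^n\omega^p$ is smooth and $|v_t|\Omega_t^l\lesssim|u|\delta^{-2l}\alpha^l$ with $l\le k-1$. The contribution of $\omega^q$ is bounded, by Proposition \ref{p:polar} with $s=2$. Hence
\begin{equation}\label{e:two}
(t-1)\Theta(L^nS,R)\lesssim O_n(1)+D^{-p}\int F^*G_{S_t}\wedge\Psi_t .
\end{equation}

Apply Proposition \ref{p:polar} to $S_t$ and $\Psi_t$, with $s_0=t$. We have $R_j/t=D^{-p}F_*\pi_{2*}\tilde R_{j,t}$, where
\[
\tilde R_{j,t}:=t^{-1}\,\Omega_t^{k-b+1}\wedge(R\otimes w_j[Y_j]).
\]
Since $|v_t|\le t+1$, the integration by parts used for Lemma \ref{l:w}(ii) gives $\|\tilde R_{j,t}\|\lesssim D^{j+1}$. Let $\tilde R_j$ be the limits along a common sequence $t\to\infty$. They are supported by $\Delta$, because $\Omega_t=\Omega$ outside smaller and smaller neighbourhoods of $\Delta$. They are also closed. Indeed, use the Cauchy--Schwarz inequality as above with $\epsilon=1/2$, and push both integrals to $Y_j$ by $\pi_2$. Lemma \ref{l:w}(iii),(iv) then gives $|\langle d\tilde R_{j,t},\Phi\rangle|^2\le O_n(1)\,t^{-2}t^{3/2}$.

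By Federer's support theorem, $\pi_{2*}\tilde R_j=\pi_{1*}\tilde R_j$. Now $\pi_{1*}\tilde R_{j,t}$ is the product of $R$ with a smooth form of bi-degree $(j-b+1,j-b+1)$. So it vanishes for $j<b-1$. For $j=b-1$, this form is the function
\[
x\mapsto t^{-1}\int_{Y_j}w_j\,\big(\omega+dd^cv_t(x,\cdot)\big)^{k-j},
\]
which is $\lesssim D^b$ by Lemma \ref{l:w}(ii). Therefore the limit of $R_j/t$ is zero for $j<b-1$ and is $\lesssim\Lambda^nR$ for $j=b-1$. For $j\ge b$ it is positive closed, of bounded mass and dimension less than $i$. We conclude by dividing \eqref{e:two} by $t$ and letting $t\to\infty$, then $s\to\infty$.
\end{proof}

\section{Preimages of points near totally invariant sets}\label{s:points}

Let $\mu_n^a$ be the probability measure equidistributed on $f^{-n}(a)$, with multiplicities. For $E\in\Fs$, let $E'$ be the union of the members of $\Fs$ strictly contained in $E$, and $E^*$ the union of the $d$-superattracting ones among them. We write $e:=\dim E$ and $\kappa:=k-e$. The first two lemmas use the counting arguments of Briend and Duval \cite{BrD01}. The first is also close to \cite{Gig14}.

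\begin{lemma}\label{l:generic}
Given $E\in\Fs$, $t\ge1$ and $0<\epsilon<1$, there are $l$ and $A$ such that
$\mu_l^a\{h_P>A(1+h_{E'}(a))\}\le\epsilon$
for all $a\in E$ and all $P$ of degree $t$ with $\max_E\|P\|=1$.
\end{lemma}

\begin{proof}
We can assume that $e\ge1$. The local degree of $f$ is $d^\kappa$ at generic points of $E$. Let $\Sigma\subsetneq E$ be the analytic set where it is larger. We claim that $\frac1l\sum_{j=1}^l\mu_j^a(\Sigma)\to0$ uniformly in $a\in E\setminus E'$.

If not, a limit of such averages along an ultrafilter gives a finitely additive probability $m$ on the subsets of $E$, with $m(\Sigma)>0$, $m(E')=0$, and $\int\phi\,dm=\int d^{-k}f_*\phi\,dm$ for all bounded $\phi$. Consider the irreducible subvarieties of positive measure and of minimal dimension. Their pairwise intersections are null, so finitely many of them have maximal measure. Let $Y$ be one of these. The function $d^{-k}f_*1_Y\le1_{f(Y)}$ takes finitely many values and has integral $m(Y)$. Hence $f(Y)$ also has maximal measure, and equality holds on a Zariski dense subset of $f(Y)$. As $f$ is open, $f^{-1}(f(Y))=Y$. So the union of these varieties is totally invariant. It is thus contained in $E'$, a contradiction.

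By B\'ezout's theorem, $f^{-l}(a)$ has at most $t\deg(E)\,d^{(e-1)l}$ distinct points in $\{P=0\}$. A point whose first $l$ iterates visit $\Sigma$ at most $l/(2k)$ times has mass at most $d^{-el+l/2}$. Therefore
\[
\mu_l^a\{P=0\}\le t\deg(E)\,d^{-l/2}+\frac{2k}l\sum_{j=1}^l\mu_j^a(\Sigma)\le\epsilon
\]
for a large $l$ and all $a\in E\setminus E'$. Order the $d^{kl}$ values of $\|P\|$ on $f^{-l}(a)$ increasingly, and take the one of rank $\lfloor\epsilon d^{kl}\rfloor+1$. It is a continuous semi-algebraic function of $(P_{|E},a)$, which vanishes only if $a\in E'$. \L ojasiewicz's inequality gives $A$.
\end{proof}

For $P$ of degree $t$, let $N_nP$ be its norm under $F$. This is a polynomial of degree $tD^{k-1}$, which depends polynomially on $P$ and satisfies
\begin{equation}\label{e:norm}
D^{-k}h_{N_nP}(a)=\int h_P\,d\mu_n^a+O(t).
\end{equation}

\begin{lemma}\label{l:branches}
For every $\epsilon>0$ there is a hypersurface $\Gamma$ with the following property. If $P\neq0$ is normalized of degree $t$, $D\ge2t/\epsilon$, $b\notin\Gamma$, $m\ge0$ and $\lambda>0$, then
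\[
\mu_n^b\{h_P>\lambda\}\le\epsilon+\lambda^{-1}\Big(D^{-k}\big(m\,h_\Gamma(b)-\log\|N_nP(b)\|_m\big)+C_{t,n}\Big).
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be the set of critical values of $f^{j_0}$, with $j_0$ large. Lift $b$ to a unit vector. For a generic unit vector $\xi$, consider the disc $\{b+\zeta\xi:|\zeta|\le\varrho\}$, where $\varrho:=\fr 12\dist(b,\Gamma)$. It avoids $\Gamma$. The preimage under $f^j$ of the line containing it has degree $d^{(k-1)j}$. So, by B\'ezout's theorem, $O(d^{(k-1)j})$ inverse branches of $f^j$ on the disc meet the critical values of $f$. Likewise, at most $tD^{k-1}$ inverse branches of $F$ meet $\{P=0\}$. If $j_0$ is large, $F$ thus has at least $(1-\epsilon)D^k$ inverse branches on the disc which avoid $\{P=0\}$.

Lift such a branch to a map $\phi$ with $F(\phi(\zeta))=b+\zeta\xi$. Then $\log|\phi|=O(1)$ and $\log|P\circ\phi|$ is harmonic. By \eqref{e:norm}, the integral of $h_P$ over the corresponding part of $\mu_n^b$ is at most $O(t)$ plus the mean value of $D^{-k}h_{N_nP}$ on the circle $|\zeta|=\varrho$. For a suitable $\xi$, one of the coefficients of order at most $m$ of the polynomial $\zeta\mapsto N_nP(b+\zeta\xi)$ is comparable to $\|N_nP(b)\|_m$, with constants depending on $t$ and $n$. The mean value of $h_{N_nP}$ is then at most $-m\log\varrho-\log\|N_nP(b)\|_m+C_{t,n}$. We conclude by Markov's inequality.
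\end{proof}

Let $E\ne X$, and let $\mathfrak a$ be an ideal which contains a power of the ideal $I_E$ and is generated by polynomials of a common degree. Let $\mathbf e(\mathfrak a)$ be its Samuel multiplicity at the generic point of $E$. Let $\beta_n(\mathfrak a)D^{k-1}$ be the vanishing order along $E$ of $N_nP$, where $P$ is a generic linear combination of the generators.

\begin{lemma}\label{l:super}
For $E\in\Fs\setminus\{X\}$, the following hold.
\begin{itemize}
\item[{\rm(i)}] $\beta_n(\mathfrak a)\le\mathbf e(\mathfrak a)^{1/\kappa}$.
\item[{\rm(ii)}] $E$ is $d$-superattracting if and only if $\liminf\beta_n(I_E)>0$.
\item[{\rm(iii)}] In that case there is $0<c_0<1$ such that, for every $n$ and all $s$ large enough, $h_E(a)\ge Ds$ implies $\mu_n^a\{h_E\ge2c_0s\}\ge3c_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a germ of $\kappa$-dimensional manifold transverse to $E$ at a generic point. Its preimage under $F$ consists of $D^e$ transverse germs, each mapped onto it with degree $D^\kappa$. On one of them, let $\mathfrak m$ be the maximal ideal and $\mathfrak b$ the pull-back of the maximal ideal. Restricting $N_nP$ to a generic line in the first germ gives
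$\beta_n(\mathfrak a)=D^{1-\kappa}\mathbf e(\mathfrak a^{[1]},\mathfrak b^{[\kappa-1]})$,
a normalized mixed multiplicity. By Teissier's inequalities \cite[Section 1.6.B]{Laz04}, the sequence $j\mapsto\mathbf e(\mathfrak a^{[\kappa-j]},\mathfrak b^{[j]})$ is log-convex. Its end terms are $\mathbf e(\mathfrak a)$ and $D^\kappa$, which gives (i).

For $\mathfrak a=\mathfrak m$, the first two terms are $1$ and the vanishing order $\sigma_nD$ of $F^*I_E$ along $E$. Hence $\sigma_n^{\kappa-1}\le\beta_n(I_E)\le\sigma_n^{1/(\kappa-1)}$ if $\kappa\ge2$, and $\sigma_n=\beta_n(I_E)=1$ if $\kappa=1$. As $E$ is $d$-superattracting exactly when $\inf\sigma_n>0$, we get (ii).

In that case, the definition and \eqref{e:norm} give a constant $c>0$, independent of $n$, such that
\[
\max_{f^{-n}(a)}h_E\le\frac{h_E(a)}{cD}+O_n(1)
\quad\text{and}\quad
\int h_E\,d\mu_n^a\ge\frac{c\,h_E(a)}D-O_n(1).
\]
These two inequalities imply (iii).
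\end{proof}

Here is the main result of this section. For $E=X$ we have $h_E\equiv\infty$, and we set $c_0:=1/3$.

\begin{proposition}\label{p:good}
Let $E\in\Fs$ be $d$-superattracting and let $K\ge1$. There is $B\ge1$ such that the following holds for all integers $t,m\ge1$, provided $n$ is large enough and then $s$ is large enough. If a point $a$ and a normalized polynomial $P$ of degree $t$ satisfy
\[
h_E(a)\ge Ds,\qquad h_\Es(a)\le KDs,\qquad h_{E^*}(a)\le s/n,\qquad\max_E\|P\|_m\ge e^{-s/n},
\]
then $\mu_n^a\{h_E\ge c_0s\text{ and }h_P\le Bms\}\ge c_0$.
\end{proposition}

\begin{proof}
The constant $B$ is chosen in Step 3. Suppose that the statement fails for some $t,m$. For infinitely many $n$ we then have a counterexample $(s_n,a_n,P_n)$. We can take $s_n$ so large that each of the countably many constants $O_n(1)$ met below is $o(s_n)$.

Fix a non-principal ultrafilter on this set of integers. To each sequence $h=(h_n)$ of non-negative functions on $X$ we attach a random variable $\bar h\in[0,\infty]$. The joint law $\mathbf P$ of these variables is the limit of the joint laws of the $h_n/s_n$ under $\mu_n^{a_n}$. For $Y\in\Fs$, consider the event
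\[
\mathcal A_Y:=\{\bar h_Y>0,\ \bar h_{Y'}=0\}.
\]
It does not change if $h_Y$ and $h_{Y'}$ are composed with a fixed iterate $f^l$. Recall also that $\mu_n^a=\int\mu_l^b\,d\mu_{n-l}^a(b)$. Below, $Q=(Q_n)$ is a sequence of normalized polynomials of a fixed degree.

\smallskip\noindent
{\bf Step 1.} \emph{If $\max_Y\|Q_n\|=e^{-o(s_n)}$, then $\bar h_Q=0$ almost surely on $\mathcal A_Y$.}

Given $\epsilon$, take $l,A$ from Lemma \ref{l:generic} for $Y$. Let $\lambda>0$ and let $\lambda'>0$ be much smaller. Suppose that $h_Y(b)>\lambda s_n$ and $h_{Y'}(b)<\lambda's_n$. The fibers of $f^l$ vary in a H\"older continuous way. Comparing $b$ with a nearest point of $Y$, we get $\mu_l^b\{h_{Q_n}>2A\lambda's_n\}\le\epsilon$ for large $n$. Now let $\lambda'$, $\lambda$, and $\epsilon$ tend to $0$ in this order.

\smallskip\noindent
{\bf Step 2.} \emph{For each $\epsilon$ there is $K'$, depending only on $f$, $K$, and $\epsilon$, with the following property. If $d^l\ge2\deg Q/\epsilon$ and $\max_Y\|N_lQ_n\|_{m'}=e^{-o(s_n)}$, then for all $\lambda>0$}
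\begin{equation}\label{e:key}
\mathbf P\big(\mathcal A_Y\cap\{\bar h_Q>\lambda\}\big)\le4\epsilon+K'\lambda^{-1}m'd^{-(k-1)l}.
\end{equation}

Let $\Gamma$ be given by Lemma \ref{l:branches}. By Lemma \ref{l:generic} for $X$, there are $l_0$ and $A$ such that $h_\Gamma\le A(1+Kd^ns_n)$ outside a set of $\mu_{l_0}^{a_n}$-measure at most $\epsilon$. At the remaining points, apply Lemma \ref{l:branches} to an equation of $\Gamma$, with $n-l-l_0$ in place of $n$, and with $m$ equal to the degree of the norm. For $K':=4AKd^{l_0}\deg\Gamma/\epsilon$, we obtain
\[
\mu_{n-l}^{a_n}\{h_\Gamma>K'd^ls_n\}\le3\epsilon
\]
for every fixed $l$ and all large $n$. Next, Step 1 applied to a suitable $(\partial^\mu N_lQ_n)\circ f^l$ shows that $s_n^{-1}\log\|N_lQ_n\|_{m'}\circ f^l$ tends to $0$ on $\mathcal A_Y$. Lemma \ref{l:branches}, applied to $Q_n$ with $l$ and $m'$ in place of $n$ and $m$, now gives \eqref{e:key}.

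\smallskip\noindent
{\bf Step 3.} Suppose that $Y$ is not $d$-superattracting. Apply \eqref{e:key} to a generic combination $Q$ of generators of $I_Y$, with $m'=\beta_l(I_Y)d^{(k-1)l}$. Since $\bar h_Q\ge\bar h_Y$, Lemma \ref{l:super}(ii) gives $\mathbf P(\mathcal A_Y)=0$. We also have $\bar h_{E^*}=0$, because $h_{E^*}\le h_{E^*}\circ F+O_n(1)$. The event $\{\bar h_E>0\}$ is covered by the $\mathcal A_Y$ with $Y\subset E$. Hence it coincides almost surely with $\mathcal A_E$.

We claim that, for a suitable $B$,
\begin{equation}\label{e:izumi}
\mathbf P\{\bar h_E>c_0,\ \bar h_P\ge Bm\}\le c_0 .
\end{equation}
If $E=X$, this follows from Step 1. Otherwise write $B=c_0B'$ with $B'$ an integer, and consider $\mathfrak a_P:=(P)+I_E^{B'm}$. If $\max_E\|P\|_m>0$, then $\mathbf e(\mathfrak a_P)\le m(B'm)^{\kappa-1}$. By Lemma \ref{l:super}(i), some combination of the generators of $\mathfrak a_P$ then has a norm vanishing along $E$ to order at most
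\[
m':=\lfloor mB'^{\,1-1/\kappa}d^{(k-1)l}\rfloor .
\]
We apply \L ojasiewicz's inequality on the compact set of normalized polynomials $P$. It gives combinations $Q_n$ of the generators of $\mathfrak a_{P_n}$, with bounded coefficients, such that $\max_E\|N_lQ_n\|_{m'}=e^{-o(s_n)}$. On the event in \eqref{e:izumi} we have $\bar h_Q\ge Bm$. By \eqref{e:key}, its probability is at most $4\epsilon+K'c_0^{-1}B'^{-1/\kappa}$. Taking $\epsilon:=c_0/8$ and then $B'$ large proves \eqref{e:izumi}, with $B$ independent of $t$ and $m$.

Together with Lemma \ref{l:super}(iii), this shows that the open event $\{\bar h_E>c_0,\ \bar h_P<Bm\}$ has probability at least $2c_0$. This contradicts the choice of $(s_n,a_n,P_n)$.
\end{proof}

\section{Equidistribution and rigidity}\label{s:proof}

\subsection{Necessity of the conditions}
The mass of $L^nS$ on $\Es$ is at least that of $S$, whereas $T^p$ has no mass on proper analytic sets. So \eqref{e:cv} implies (a). Since the excess is upper semi-continuous and vanishes for $T^p$, the next lemma shows that \eqref{e:cv} also implies (b).

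\begin{lemma}\label{l:persist}
If $E\in\Fs\setminus\{X\}$ is $d$-superattracting, then $\ex(S,E)\lesssim\ex(L^nS,E)$ uniformly in $n$.
\end{lemma}

\begin{proof}
Let $Q:=S\wedge\omega^{k-p-l}$, with $l$ as in the definition of the excess. Let $m$ be the restriction of $\omega_{(\rho_E)_{Ds}}^l\wedge Q$ to $\{\rho_E\le-Ds\}$. Its mass is at least $\ex(S,E)$. The measure $\int\mu_n^a\,dm(a)$ is bounded by $\omega_\psi^l\wedge L^nQ$, where $\psi:=D^{-1}(\rho_E)_{Ds}\circ F+g_n$. By Lemma \ref{l:super}(iii), for large $s$ it gives mass at least $3c_0\ex(S,E)$ to $\{\rho_E\le-cs\}$, with $c>0$ independent of $n$. Since $|\psi|\le2s$, Lemma \ref{l:dom} gives $\ex(S,E)\lesssim\nu(L^nQ,\rho_E)$. We conclude by Lemma \ref{l:energy}(iii).
\end{proof}

\subsection{Densities at many times}
Call a positive closed current \emph{pure} if it is supported by an irreducible variety $Z$ and has no mass on proper subvarieties of $Z$. By the Skoda--El Mir theorem and induction on $\dim Z$, every positive closed current is a countable sum of pure ones. So pure currents suffice to compute $\vartheta_i$.

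\begin{proposition}\label{p:many}
Let $E\in\Fs$ be $d$-superattracting of dimension $e\ge1$, and let $K,N\ge1$ be integers. There are integers $N\le n_1<\dots<n_N$ with the following property. Let $V\in\Cs_p$ satisfy {\rm(a)} and {\rm(b)}, and set $V_j:=L^{n_N-n_j}V$. Let $R$ be pure, of mass $1$ and dimension $i<p$, with $Z\subset E$ and $Z\not\subset E^*$. Then
\[
\frac1N\sum_{j=1}^N\Theta(V_j,\Lambda^{n_j}R)\le\frac CK+C_KN^{-1/e}+C_{K,N}\max_j\vartheta_{i-1}(V_j).
\]
The constants depend only on $f$ and on their indices.
\end{proposition}

\begin{proof}
Take $c_0$ and $B$ from Proposition \ref{p:good}. Set $\eta:=\eta_KN^{-1/e}$, where $\eta_K>0$ is small enough and independent of $N$. We write $F_j:=f^{n_j}$ and $D_j:=d^{n_j}$.

\smallskip\noindent
{\bf Auxiliary polynomials.}
Suppose that $n_1,\dots,n_j$ are chosen, with $0\le j<N$. We claim that there is $t=t_j$, independent of $Z$, and a polynomial $P_j(x,y)$ of bi-degree $(t,t)$ with two properties. First, $\psi_j:=t^{-1}\log\|P_j\|$ is a weight, and
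\begin{equation}\label{e:vanish}
\psi_j\le4\eta D_l^{-1}\,u\circ(F_l\times F_l)\quad\text{on }X\times Z\text{ for }1\le l\le j .
\end{equation}
Second, some derivative $\partial_x^\mu P_j$ of order at most $m_j:=\lfloor\eta t/B\rfloor$ is not identically zero on $E\times Z$.

Let $\mathcal B$ be the homogeneous coordinate ring of $Z$, and let $t$ be a large multiple of $k+1$. Every monomial of degree $2t$ is divisible by a monomial of degree $k+1$ in the powers $y_l^{t/(k+1)}$. Hence $\dim\mathcal B_{t'}\le\binom{2k+1}k\dim\mathcal B_t$ for $t'\le2t$. We look for $P_j$ in $\mathcal H:=\C[x]_t\otimes\mathcal B_t$.

The ring $\C[x]$ is a free graded module over $\C[F_l]$, with a finite basis $(H_\iota)$. So each element of $\mathcal H$ is uniquely a sum $\sum_\iota H_\iota(x)P^\iota(F_l(x),y)$, where $P^\iota$ has degree $t/D_l+O(1)$ in its first variable. We require that all the derivatives of $P^\iota$ of order $\lceil2\eta t/D_l\rceil-1$ in this variable vanish at $(F_l(y),y)$ for $y\in Z$. By Euler's identity and Taylor's formula, this gives \eqref{e:vanish} after scaling $P_j$. Each condition takes values in some $\mathcal B_{t'}$ with $t'\le2t$. So, for all $l\le j$ together, these conditions define a subspace of codimension $\lesssim N\eta^k\dim\mathcal H$.

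Now choose $\kappa$ elements $G_l$ of $I_E$ which are transverse at a generic point of $E$, and $e+1$ linear forms $\ell_l$ which are algebraically independent on $E$. The products $G^\mu\ell^{\mu'}$ of degree $t$ with $|\mu|\le m_j$ are linearly independent modulo the polynomials of order larger than $m_j$ along $E$. So the subspace where the second property fails has codimension $\gtrsim(\eta/B)^\kappa\dim\mathcal H$. Since $N\eta^k=\eta_K^e\eta^\kappa$, this codimension is the larger one, and the claim follows.

We choose $n_{j+1}>\max(n_j,N)$ so large that Proposition \ref{p:good} applies to $t_j$, $m_j$, and $n=n_{j+1}$. This completes the inductive construction.

\smallskip\noindent
{\bf The good sets.}
Let $Q:=L^{n_N}V\otimes R$. Its dimension is $r:=k-p+i\le k-1$. By Lemma \ref{l:excess}, all the currents $L^nV$ satisfy (a) and (b). For large $s$, set $s_j:=4^{-j}s$ and
\[
\phi_j:=D_j^{-1}\,u_{D_js_j}\circ(F_j\times F_j)+g_{n_j}(x)+g_{n_j}(y).
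\]
Let $\lambda_j$ be the restriction of $\alpha_{\phi_j}^r\wedge Q$ to
\[
W_j:=\{(x,y)\in X\times Z:u(F_jx,F_jy)\le-D_js_j\}.
\]
Write $\sigma:=D_js_j$. The image of $\lambda_j$ under $F_j\times F_j$ is the restriction of $\alpha_{u_\sigma}^r\wedge(V_j\otimes\Lambda^{n_j}R)$ to $\{u\le-\sigma\}$. So $\|\lambda_j\|\ge\Theta(V_j,\Lambda^{n_j}R)$. Moreover, $\lambda_j$ is a pull-back by $F_j\times{\rm id}$. Hence the conditional law of $x$, given $a:=F_j(x)$ and $y$, is $\mu_{n_j}^a$. We check the hypotheses of Proposition \ref{p:good} for $a$, $P_{j-1}(\cdot,y)$, and $s_j$.

We have $h_E(a)\ge\sigma$ because $F_j(y)\in E$. Integration by parts and (a) give
\[
\int-(\rho_\Es)_{K\sigma}(x)\,\alpha_{u_\sigma}^r\wedge(V_j\otimes\Lambda^{n_j}R)\lesssim\sigma+\int-(\rho_\Es)_{K\sigma}\,V_j\wedge\omega^{k-p}=\sigma+o(\sigma).
\]
So $h_\Es(a)\le K\sigma$ outside a set of measure $\lesssim1/K$, for large $s$.

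For the last two hypotheses, choose $x_0\in E$ and $|\mu|\le m_{j-1}$ such that $\partial_x^\mu P_{j-1}(x_0,\cdot)$ is not identically zero on $Z$. Among fixed generators of $I_{E^*}$, choose $G$ not identically zero on $F_j(Z)$. The polynomial $\tilde G(y):=\partial_x^\mu P_{j-1}(x_0,y)\,G(F_j(y))$ has degree bounded independently of $Z$. Normalize it and let $\gamma:=\log\|\tilde G\|/\deg\tilde G$. There is $\tau>0$, independent of $Z$, such that the two hypotheses hold on $W_j\cap\{\gamma(y)>-\tau s_j\}$ for large $s$. Since $R$ is pure, Lemmas \ref{l:dom} and \ref{l:lower} give
\[
\limsup_{s\to\infty}\lambda_j\{\gamma(y)\le-\tau s_j\}\le C_{K,N}\,\vartheta_{i-1}(V_j).
\]
Set $\mathcal G_j:=W_j\cap\{h_E(x)\ge c_0s_j,\ \psi_{j-1}\ge-\eta s_j\}$. As $Bm_{j-1}\le\eta t_{j-1}$, Proposition \ref{p:good} yields
\begin{equation}\label{e:lowerG}
\liminf_{s\to\infty}\lambda_j(\mathcal G_j)\ge c_0\Big(\Theta(V_j,\Lambda^{n_j}R)-\frac CK-C_{K,N}\,\vartheta_{i-1}(V_j)\Big).
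\end{equation}

\smallskip\noindent
{\bf A single dominating current.}
Let $\theta$ be a large multiple of $\eta$, with a ratio depending only on $f$, so that $\theta\rho_E(x)\le-4\eta s_j$ on $\mathcal G_j$ for large $s$. We have $\theta\le1$ since $\eta_K$ is small. If $E=X$, we read $\rho_E\equiv-\infty$. Define
\[
\Phi_j:=\psi_{j-1}+\eta\phi_j-\eta s_j
\quad\text{and}\quad
\Phi:=\max\big(-4\eta s_1,\ \theta\rho_E(x),\ \Phi_1,\dots,\Phi_N\big).
\]
The function $\Phi/2$ is continuous and $\alpha$-psh, whatever $N$ and the $n_j$ are.

On $\mathcal G_j$ we have $\Phi_j\ge-3\eta s_j-O(1)$. All the other entries of the maximum are at most $-4\eta s_j$ there. Indeed, $\Phi_l\le-\eta s_l$ for $l<j$, while for $l>j$ we use $\Phi_l\le\psi_{l-1}$ and \eqref{e:vanish}. So, for large $s$, the sets $\mathcal G_j$ are disjoint. Near $\mathcal G_j$ we have $\Phi=\Phi_j$, and hence $\alpha_{\Phi/2}\ge\frac\eta2\alpha_{\phi_j}$.

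We also have $\Phi=\theta\rho_E(x)$ on $\{\theta\rho_E(x)>-\eta s_N\}$, and this set misses all the $\mathcal G_j$. By \eqref{e:stokes}, (b), and Lemma \ref{l:excess}(ii),
\[
\limsup_{s\to\infty}\ (\eta/2)^r\sum_j\lambda_j(\mathcal G_j)\le\nu\big(Q,\theta\rho_E(x)/2\big)\lesssim\nu(L^{n_N}V,\theta\rho_E/2)\lesssim\eta^\kappa .
\]
If $E=X$, the same bound holds with $\kappa=0$, since $\|Q\|\lesssim1$. As $r-\kappa\le e-1$, we get $\limsup\sum_j\lambda_j(\mathcal G_j)\lesssim\eta^{1-e}=\eta_K^{1-e}N^{1-1/e}$. Together with \eqref{e:lowerG}, this proves the proposition.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:main}]
Let $S$ satisfy (a) and (b). We show by induction on $i\le p-1$ that $\vartheta_i(L^MS)\to0$ as $M\to\infty$. For $i=-1$ there is nothing to prove.

Let $R$ be pure, of mass $1$ and dimension $i$. Let $E$ be minimal among the $d$-superattracting members of $\Fs$ which contain $Z$. If $E$ is a point, Lemma \ref{l:dom} gives $\Theta(L^MS,R)\lesssim\ex(L^MS,E)=0$. Otherwise, apply Proposition \ref{p:many} to $V:=L^{M-n_N}S$. Since $L^MS=L^{n_j}V_j$, Corollary \ref{c:two} gives, for each $j$,
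\[
\Theta(L^MS,R)\lesssim\Theta(V_j,\Lambda^{n_j}R)+\vartheta_{i-1}(V_j)+d^{-N}.
\]
We average over $j$. The family $\Fs$ is finite, and the integers $n_j$ depend only on $E$, $K$, and $N$. So the induction hypothesis gives
\[
\limsup_{M\to\infty}\vartheta_i(L^MS)\lesssim K^{-1}+C_KN^{-1/k}+d^{-N}.
\]
Letting $N\to\infty$ and then $K\to\infty$ completes the induction.

Finally, let $S_n\to S$ in $\Cs_p$. Corollary \ref{c:one}, applied to the currents $L^MS_{n+M}$, gives
\[
\limsup_{n\to\infty}\|L^nS_n-T^p\|_{\mathcal C^{-2}}\lesssim\vartheta_{p-1}(L^MS)
\]
for every $M$. Hence $L^nS_n\to T^p$, and in particular \eqref{e:cv} holds.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{c:rigid} and \ref{c:var}]
Corollary \ref{c:var} follows from Theorem \ref{t:main} and Lemma \ref{l:excess}(i).

Assume property (iii) of Corollary \ref{c:rigid}. A current in $\Cs_p$ has no mass on an analytic set of dimension less than $k-p$, so every $S\in\Cs_p$ satisfies (a) and (b). We have just seen that $L^nS_n\to T^p$ whenever $S_n\to S$. As $\Cs_p$ is compact, (ii) follows. Clearly (ii) implies (i).

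Suppose now that (iii) fails for some $E$. If $\dim E\ge k-p$, take $S\in\Cs_p$ supported by $E$. Otherwise $E$ is $d$-superattracting, and we take $S=[H]/\deg H$ with $H\supset E$, so that $\ex(S,E)>0$. Let $S'$ be a limit value of the Ces\`aro means of the $L^nS$, for the original map $f$. Then $LS'=S'$. In the first case $S'$ is supported by $\Es$. In the second case $\ex(S',E)>0$, by Lemma \ref{l:persist} and semi-continuity. So $S'\ne T^p$, and (i) fails.
\end{proof}

\begin{remark}
The proof gives no rate in \eqref{e:cv}, and conditions (a) and (b) alone cannot imply one. For $f(z)=z^d$ on $\mathbb P^1$, measures on $\C^*$ whose mass accumulates at $0$ can converge as slowly as one wishes.
\end{remark}

\end{document}
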